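# Nonlinear Stability of Discrete Shock Profiles for Systems of Conservation Laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider conservative finite difference schemes with ordinary numerical viscosity for systems of conservation laws. We show that their spectrally stable discrete shock profiles are nonlinearly orbitally stable, for Lax shocks of any amplitude and any rational speed. This answers a question of Serre for this class of schemes. Small summable perturbations converge to the profile selected by their mass. If the whole family of profiles is spectrally stable, then smallness in $\ell^2$ suffices for orbital stability.

The lattice prevents the position of the shock from being factored out. We therefore treat it as a slowly varying phase, which we freeze over long time windows. The waves that leave the shock are controlled by an interaction functional for their energy densities.

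## 1 Introduction

In this paper we prove that spectral stability implies nonlinear stability for the shock profiles of conservative difference schemes
$$
u_j^{n+1}=u_j^n-\big[F(u^n_{j-m+1},\dots,u^n_{j+m})-F(u^n_{j-m},\dots,u^n_{j+m-1})\big]. \tag{1.1}
$$
Such schemes approximate the system $u_t+f(u)_x=0$, with $f(u)=F(u,\dots,u)\in\mathbb R^d$. The ratio $\Delta t/\Delta x$ has been absorbed into $F$. A typical choice is the modified Lax–Friedrichs flux
$$
F(u_0,u_1)=\tfrac12\big(f(u_0)+f(u_1)\big)-\tfrac\nu2(u_1-u_0). \tag{1.2}
$$
We do not assume that the shock is weak, that the scheme is monotone or that the system has an entropy.

**Discrete shock profiles.** A scheme represents a shock by a travelling wave that connects its two end states. Jennings [13] constructed such profiles for monotone scalar schemes and proved their stability. For systems, profiles of weak shocks were found by Majda and Ralston [17] and Michelson [18] at rational speeds, and by Liu and Yu [16] at Diophantine speeds. The notes of Serre [22] survey the subject.

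**Stability of weak shocks.** The classical nonlinear stability results for systems concern small amplitudes. Liu and Xin [15] treated zero-mass perturbations for the Lax–Friedrichs scheme. Further results were obtained by Ying [24], Liu and Yu [16] and Michelson [19].

**Stability of large shocks.** For large shocks the natural hypothesis is spectral stability. This is known to imply nonlinear stability for viscous shocks [25] and for semidiscrete shocks [1, 2]. The fully discrete counterpart is Open Problem 5.3 in [22]; see also the formulation in [4, §1.1].

Building on work of Godillon [8], Coeuret [4] proved *linear* stability for stationary profiles of systems, under a commutation assumption on the scheme. He then obtained nonlinear stability for *scalar* stationary profiles in polynomially weighted spaces [5]. Coulombel and Faye [6] treated the scalar Lax–Wendroff scheme. The nonlinear problem for systems and the case of nonzero rational speeds are both left open in [4].

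We resolve both for schemes that are dissipative of order two. We also allow perturbations that merely lie in $\ell^2$, and so need not have finite mass.

**Slowly varying phases.** A stationary profile belongs to a curve $\Phi(\theta)$ of profiles. These are not translates of each other, so no change of frame removes $\theta$ from the problem.

Hupkes and Morelli [10] met a similar obstruction when constructing travelling corners on lattices. Extending [11], they keep the phase as an unknown, fix it by an orthogonality condition and require only its increments to be small. They solve a projected linear problem for constant phase, and pass to slowly varying phases by freezing coefficients. We use this strategy with time in the role of their transverse coordinate. In particular, the shock is allowed to drift arbitrarily far.

**Radiation.** In our problem the essential spectrum touches the unit circle, so we cannot reduce to a center manifold. Shocks of systems also emit outgoing waves, which interact and send new waves back.

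We split this feedback loop in two. A linear estimate bounds the energy seen near the shock by the energy of the incoming waves. A nonlinear estimate shows that little of the emitted energy returns. The first is a smoothing estimate in the sense of Kato [14]; bounds of this type were used for lattice solitons in [20]. The second combines characteristic weights, as in Goodman [9], with a Glimm-type functional [7] for energy densities. Such functionals are familiar from dispersive equations [12, 21]. No pointwise bounds on the Green's function of the shock are needed.

**Scope.** Our results do not cover irrational speeds, or the higher-order dissipation that is allowed in the scalar results [5, 6]. We also do not pursue algebraic decay rates.

**Organization.** The results and an example are stated in §2. In §3 we introduce the phase and formulate the central a priori estimate. After some preliminaries in §4, we study the linear problem with constant phase in §5 and the far field in §6. These are combined in §7. The limit of the phase is identified in §8.

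## 2 Main Results

We write $(Tx)_j=x_{j+1}$, $D=I-T^{-1}$ and $\mathcal F(u)_j=F(u_{j-m+1},\dots,u_{j+m})$. The scheme (1.1) then reads
$$
u^{n+1}=\mathcal S(u^n),\qquad \mathcal S(u)=u-D\mathcal F(u).
$$
The norm of $\ell^p(\mathbb Z)$ is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$. For $\gamma\in\mathbb R$, the space $X_\gamma$ has the norm $\|e^{\gamma|j|}x\|$. We identify an operator $\sum_p c_pT^p$ with its symbol $\sum_pc_pe^{\mathrm ip\zeta}$.

We begin with stationary shocks. Moving shocks are reduced to this case in §2.1.

- **(HF)** The flux $F:(\mathbb R^d)^{2m}\to\mathbb R^d$ is $C^3$-smooth.
- **(HΦ)** There is a sequence $\Phi_*$ with $\mathcal S(\Phi_*)=\Phi_*$ that has limits $u_\pm$ as $j\to\pm\infty$.

Only the values of $F$ near the profiles will matter. The linearizations at $\Phi_*$ and $u_\pm$ are
$$
\mathcal L_*=I-D\mathcal A_*,\quad \mathcal A_*=\mathcal F'(\Phi_*),\qquad G_\pm=I-D\mathcal A_\pm,\quad \mathcal A_\pm=\mathcal F'(u_\pm).
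$$
Note that $\mathcal A_\pm(0)=f'(u_\pm)$. The first spectral condition concerns the end states.

- **(HS1)** The eigenvalues of $f'(u_\pm)$ are real, simple and nonzero. There is $c>0$ such that the spectral radius of $G_\pm(\zeta)$ is at most $e^{-c\zeta^2}$ for $|\zeta|\le\pi$.

Let $E_+$ be spanned by the eigenvectors of $f'(u_+)$ with positive eigenvalues, and $E_-$ by those of $f'(u_-)$ with negative eigenvalues. These are the outgoing directions. The spectral projection of $f'(u_\pm)$ with kernel $E_\pm$ is denoted by $\pi_\pm$. It selects the incoming directions.

- **(HS2)** The operator $\mathcal L_*$ has no $\ell^2$-eigenvalue $z\ne1$ with $|z|\ge1$.
- **(HS3)** The kernel of $\mathcal L_*-I$ in $\ell^2$ is spanned by a summable sequence $\phi_*$ with $\sum_j\phi_{*,j}\neq0$, and
$$
\mathbb R^d=E_-\oplus E_+\oplus\mathbb R\textstyle\sum_j\phi_{*,j}.
$$

Condition (HS3) is the discrete Liu–Majda condition. It includes the Lax condition $\dim E_-+\dim E_+=d-1$, and it plays the role of the simple zero of the Evans function at $z=1$ in [4, 22]. We do not require the coefficients of the scheme to commute or to be invertible.

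**Lemma 2.1** (see §4). *Assume (HF), (HΦ) and (HS1)–(HS3). Then $\Phi_*$ approaches $u_\pm$ exponentially. There are $\gamma>0$, $0<\theta_*<\frac12$ and a $C^2$-smooth curve $\Phi:[-\theta_*,\theta_*]\to\Phi_*+X_\gamma$ of fixed points of $\mathcal S$, with $\Phi(0)=\Phi_*$ and $\Phi'(0)=\phi_*$.*

Our first theorem requires the spectral stability of a single profile.

**Theorem 2.2** (see §8). *Assume (HF), (HΦ) and (HS1)–(HS3), and take $\theta_*$ sufficiently small. There are $\varepsilon_0,K>0$ such that the following holds whenever $\varepsilon=\|u^0-\Phi_*\|_1\le\varepsilon_0$.*

1. *We have $\|u^n-\Phi_*\|\le K\varepsilon$ for all $n\ge0$.*
2. *There is a unique $\theta_\infty\in[-\theta_*,\theta_*]$ with $\sum_j\big(u^0-\Phi(\theta_\infty)\big)_j\in E_-\oplus E_+$. It satisfies $|\theta_\infty|\le K\varepsilon$.*
3. *We have $\|u^n-\Phi(\theta_\infty)\|\to0$ as $n\to\infty$.*

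Perturbations in $\ell^2$ can have infinite mass, so the phase should not be expected to stay small. We then need the entire family to be spectrally stable.

- **(HG)** For some $\gamma>0$ there is a $C^2$-smooth curve $\Phi:\mathbb R\to\Phi_*+X_\gamma$ of fixed points of $\mathcal S$, with $\Phi(0)=\Phi_*$, $\Phi'(\theta)\ne0$ and $\Phi(\theta+1)=T^{-1}\Phi(\theta)$. Every $\Phi(\theta)$ satisfies (HS2) and (HS3).

**Theorem 2.3** (see §3). *Assume (HF), (HΦ), (HS1) and (HG). There are $\varepsilon_0,K>0$ such that, whenever $\varepsilon=\|u^0-\Phi_*\|\le\varepsilon_0$, there are phases $\theta_n$ with $|\theta_0|\le K\varepsilon$ for which $w^n=u^n-\Phi(\theta_n)$ satisfies*
$$
\sup_{n\ge0}\|w^n\|^2+\sum_{n\ge0}\Big(\|Dw^n\|^2+|\theta_{n+1}-\theta_n|^2\Big)\le K\varepsilon^2 .
$$
*In particular, $\|u^n-\Phi(\theta_n)\|_\infty\to0$ and $\theta_n=o(\sqrt n)$.*

### 2.1 Moving shocks

A profile with speed $p/q$, where $q\ge1$, is a fixed point of $T^p\mathcal S^q$. We can write
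$$
T^p-I=DS_p, \tag{2.1}
$$
where $S_p$ is $\operatorname{sign}(p)$ times a sum of $|p|$ shifts. Hence
$$
T^p\mathcal S^q(u)=u-D\Big[T^p\sum_{k=0}^{q-1}\mathcal F(\mathcal S^ku)-S_pu\Big].
$$
This is again a scheme of the form (1.1). Its flux on constants is $qf(u)-pu$, and its symbols at the end states are $e^{\mathrm ip\zeta}G_\pm(\zeta)^q$. It satisfies (HS1) if $G_\pm$ obeys the dissipativity bound and the eigenvalues of $f'(u_\pm)$ are real, simple and different from $p/q$.

Both theorems therefore apply to $T^{np}u^{nq}$, with (HS2), (HS3) and (HG) imposed on the iterated scheme. The intermediate time steps are controlled by the local Lipschitz continuity of $\mathcal S$.

### 2.2 A class of large shocks

Consider (1.2) with $0<\nu<1$, and write $u=(s,y)\in\mathbb R\times\mathbb R^{d-1}$. Suppose that $f\in C^3$, that $f(s,0)=(f_1(s),0)$, and that the lower right block of $f'(s,0)$ is $\operatorname{diag}(c_2(s),\dots,c_d(s))$. The remaining couplings are arbitrary.

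Take $u_\pm=(s_\pm,0)$ with $s_+<s_-$, and assume that
$$
f_1<f_1(s_+)=f_1(s_-)\ \text{ on }(s_+,s_-),\qquad f_1'(s_+)<0<f_1'(s_-).
$$
Assume also that $|f_1'|<\nu$ and $0<|c_k|<\nu$ on $[s_+,s_-]$, and that $f'(u_\pm)$ has simple eigenvalues. Then (HS1) holds, since each eigenvalue of $G_\pm(\zeta)$ is a convex combination of $e^{-\mathrm i\zeta}$, $1$ and $e^{\mathrm i\zeta}$ with positive weights.

The scalar flux $F_1(s,s')$ increases in $s$ and decreases in $s'$. The relation $F_1(s,s')=f_1(s_\pm)$ therefore defines an increasing diffeomorphism $s\mapsto s'<s$ of $(s_+,s_-)$, with hyperbolic fixed points at the ends. Conjugating it to a translation gives a curve $\Phi_j(\theta)=(U(j-\theta),0)$ with $U'<0$ and the regularity required in (HG).

The linearization is block triangular. Its diagonal blocks are tridiagonal, with positive entries and column sums one. An eigenvector of such a block with $|z|\ge1$ and $z\ne1$ would be summable, by the decay argument in the proof of Lemma 2.1. Equality in the triangle inequality then forces its entries to have a common argument, so that $z=1$. This proves (HS2).

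For $z=1$ and $k\ge2$, an element of the kernel of the $k$-th block obeys
$$
\big(\nu+c_k(s_j)\big)x_j=\big(\nu-c_k(s_{j+1})\big)x_{j+1},\qquad s_j=U(j-\theta).
$$
Nonzero solutions grow at one end. The full kernel is thus spanned by $\Phi'(\theta)$, whose sum is a nonzero multiple of $(1,0)$. Each $c_k$ contributes one outgoing eigenvector, and the $y$-components of these vectors form a basis of $\mathbb R^{d-1}$. This proves (HS3), so both theorems apply.

## 3 Problem setup

In this section we separate the phase from the remainder and state the estimate on which both theorems rest.

We put $\Theta=\mathbb R$ in the setting of Theorem 2.3, and $\Theta=[-\theta_*/2,\theta_*/2]$ in that of Theorem 2.2. Constants in $\lesssim$ and $O(\cdot)$ depend only on the scheme and the curve $\Phi$, unless indicated otherwise. We write $\langle j\rangle=(1+j^2)^{1/2}$ and $\phi(\theta)=\Phi'(\theta)$. After decreasing $\gamma$ and $\theta_*$, we have $\|\phi(\theta)\|\gtrsim1$ and
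$$
|\Phi_j(\theta)-u_\pm|+|\Phi_j'(\theta)|+|\Phi_j''(\theta)|\lesssim e^{-\gamma|j-\theta|},\qquad \pm(j-\theta)\ge0 . \tag{3.1}
$$

Fix $0<\alpha\le\gamma/2$, small enough for Lemma 4.2 below, and introduce the local norm
$$
|x|_\theta=\|e^{-\alpha|j-\theta|}x\| .
$$
Let $P_\theta$ be the orthogonal projection onto $\phi(\theta)$. Put $\mathcal L_\theta=\mathcal S'(\Phi(\theta))$ and $\mathcal M_\theta=(I-P_\theta)\mathcal L_\theta$. Since $\mathcal L_\theta\phi(\theta)=\phi(\theta)$, we have
$$
\mathcal M_\theta^k=(I-P_\theta)\mathcal L_\theta^k,\qquad k\ge1. \tag{3.2}
$$

For $\theta\in\Theta$ and small $\|x\|$, consider the function
$$
\kappa\mapsto\big\langle\phi(\theta+\kappa),\,\Phi(\theta)+x-\Phi(\theta+\kappa)\big\rangle_{\ell^2} .
$$
Its value at zero is $O(|x|_\theta)$, and its derivative is $-\|\phi(\theta)\|^2+O(|\kappa|+\|x\|)$. It therefore has a unique small zero $\kappa(\theta,x)=O(|x|_\theta)$. We define
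$$
\theta_0=\kappa(0,u^0-\Phi_*),\qquad \theta_{n+1}=\theta_n+\kappa\big(\theta_n,u^{n+1}-\Phi(\theta_n)\big),\qquad w^n=u^n-\Phi(\theta_n).
$$
Then $P_{\theta_n}w^n=0$. Moreover, $|\theta_0|+\|w^0\|_p\lesssim\|u^0-\Phi_*\|_p$ for $p=1,2$.

**Lemma 3.1.** *If $\theta_n\in\Theta$ and $\|w^n\|$ is sufficiently small, then $\theta_{n+1}$ is defined and*
$$
|\theta_{n+1}-\theta_n|\lesssim|w^n|_{\theta_n},\qquad\|w^{n+1}\|\lesssim\|w^n\|,\qquad |w^{n+1}-\mathcal M_{\theta_n}w^n|_{\theta_n}\lesssim\|w^n\|\,|w^n|_{\theta_n}.
$$

*Proof.* Drop the index $n$ and write $x=\mathcal S(\Phi(\theta)+w)-\Phi(\theta)$. The stencil is finite, so
$$
\|x\|\lesssim\|w\|,\qquad |x|_\theta\lesssim|w|_\theta,\qquad |x-\mathcal L_\theta w|_\theta\lesssim\|w\||w|_\theta .
$$
With $\kappa=\kappa(\theta,x)$ we have $w^{n+1}=x-\kappa\phi(\theta)+O(\kappa^2)$ in $\ell^2$. This gives the first two bounds. In addition,
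$$
P_\theta w^{n+1}=(P_\theta-P_{\theta+\kappa})w^{n+1}=O(|w|_\theta^2).
$$
Hence $w^{n+1}=(I-P_\theta)x+O(|w|_\theta^2)$, which gives the third bound. ∎

Write $[\theta]=\lfloor\theta+\frac12\rfloor$ and $j_n=[\theta_n]$. We cut the remainder at the shock by setting
$$
w^n_+=\mathbf 1_{j\ge j_n}w^n,\qquad w^n_-=w^n-w^n_+ .
$$
Each half solves the scheme around a constant state, up to a localized source.

**Lemma 3.2.** *In the setting of Lemma 3.1, we have*
$$
w_\pm^{n+1}=\mathcal S(u_\pm+w^n_\pm)-u_\pm+h^n_\pm,\qquad |h^n_{\pm,j}|\lesssim e^{-\alpha|j-\theta_n|}|w^n|_{\theta_n}.
$$

*Proof.* Take the plus sign, and note that $|j_{n+1}-j_n|\le1$. The source vanishes for $j<j_n-m-1$. For $|j-j_n|\le m+1$ it is $O(|w^n|_{\theta_n})$. For larger $j$ it equals the $j$-th entry of
$$
\big[\mathcal S(\Phi(\theta_n)+w^n)-\mathcal S(\Phi(\theta_n))\big]-\big[\mathcal S(u_++w^n)-\mathcal S(u_+)\big]-\big[\Phi(\theta_{n+1})-\Phi(\theta_n)\big].
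$$
By (3.1), this entry is bounded by a multiple of
$$
e^{-\gamma|j-\theta_n|}\Big(\max_{|p|\le m}|w^n_{j+p}|+|\theta_{n+1}-\theta_n|\Big).
$$
The claim follows from $\gamma\ge2\alpha$. ∎

**Proposition 3.3** (see §7). *There are $\delta,K>0$ with the following property. If $\theta_n\in\Theta$ and $\|w^n\|\le\delta$ for $0\le n\le n_*$, then*
$$
\max_{n\le n_*+1}\|w^n\|^2+\sum_{n\le n_*}\big(\|Dw^n\|^2+|w^n|_{\theta_n}^2\big)\le K\|w^0\|^2 .
$$

*Proof of Theorem 2.3.* Choose $\varepsilon_0$ so that $K\|w^0\|^2\le\delta^2$. By induction, Proposition 3.3 applies for every $n_*$. Together with Lemma 3.1 this gives the stated bound. The last assertions follow from $\|w\|_\infty^2\le2\|w\|\|Dw\|$ and the Cauchy–Schwarz inequality. ∎

## 4 Preliminaries

Here we study the scheme at an end state and prove Lemma 2.1. We write $G$ for either of $G_\pm$, and $a_1,\dots,a_d$ for the eigenvalues of the corresponding matrix $f'(u_\pm)$.

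For a sequence $x$, put $x_j^\sharp=\sum_p\langle p\rangle^{-4}|x_{j+p}|$. Then $\|x^\sharp\|_q\lesssim\|x\|_q$ for all $q$, and $(Dx)^\sharp\lesssim x^\sharp$. Using $|x_{j+p}-x_j|\le|p|^{1/2}\|Dx\|$ and $\|x\|_\infty^2\le2\|x\|\|Dx\|$, we also obtain
$$
x^\sharp\lesssim|x|+\|Dx\|,\qquad \sum_j(x_j^\sharp)^3(Dx)_j^\sharp\lesssim\|x\|^2\|Dx\|^2 . \tag{4.1}
$$
A smooth periodic symbol $\psi$ has rapidly decaying coefficients, so
$$
|\psi x|\lesssim x^\sharp,\qquad|\psi x-\psi(0)x|\lesssim(Dx)^\sharp . \tag{4.2}
$$
Since $x^\sharp_{j+p}\lesssim\langle p\rangle^4x^\sharp_j$, such operators preserve pointwise bounds by products of $\sharp$-sequences.

The analytic matrix $(G(\zeta)-I)/(-\mathrm i\zeta)$ has the simple eigenvalues $a_i$ at $\zeta=0$. Near zero we can therefore diagonalize analytically:
$$
G=\sum_ig_i\mathbf r_i\mathbf l_i,\qquad \mathbf l_i\mathbf r_k=\delta_{ik},\qquad g_i(\zeta)=\exp\big(-\mathrm ia_i\zeta-\tfrac12\beta_i\zeta^2+O(\zeta^3)\big).
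$$
All these functions can be chosen with the symmetry $\psi(-\zeta)=\overline{\psi(\zeta)}$ for real $\zeta$. In particular $\beta_i$ is real, and (HS1) gives $\beta_i>0$.

Let $\chi$ be an even smooth cutoff with small support that equals one near zero. We multiply $g_i$ and $\mathbf r_i$ by a second such cutoff, which takes values in $[0,1]$ and equals one on $\operatorname{supp}\chi$. They then define operators with real coefficients, and $|g_i|\le e^{-c\zeta^2}$ on $[-\pi,\pi]$. With $\Pi_i=\chi\mathbf l_i$ we have
$$
\Pi_iG=g_i\Pi_i,\qquad I=\sum_i\mathbf r_i\Pi_i+(1-\chi),\qquad\|G^n(1-\chi)x\|\lesssim e^{-c'n}\|(1-\chi)x\| \tag{4.3}
$$
for some $c'>0$. From (4.2) we find
$$
\Pi_ix=\mathbf l_i(0)x+O\big((Dx)^\sharp\big),\qquad x=\sum_i\mathbf r_i(0)\Pi_ix+O\big((Dx)^\sharp\big). \tag{4.4}
$$

The following kernel bounds are of a classical type; compare [23].

**Lemma 4.1.** *Let $\psi$ be a smooth symbol, and let $K^n$ be the convolution kernel of $g_i^n\psi$. For every $N$ we have*
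$$
|K_j^n|\le C_N\langle n\rangle^{-1/2}\big\langle(j-a_in)\langle n\rangle^{-1/2}\big\rangle^{-N}. \tag{4.5}
$$
*In particular,*
$$
\sup_n\sum_j|K_j^n|+\sup_j\sum_n|K_j^n|\lesssim1,\qquad |K^n_{j-k}|\lesssim\langle j\rangle^6\langle n+|k|\rangle^{-3}\quad\text{if }a_ik\ge0 . \tag{4.6}
$$
*If $\psi=1$, then also $\big\||K^n|-K^n\big\|\lesssim\langle n\rangle^{-3/4}$.*

*Proof.* The case $n=0$ is clear. For $n\ge1$, put $\tilde g=e^{\mathrm ia_i\zeta}g_i$, which has compact support in $(-\pi,\pi)$. Then
$$
K^n_j=\frac1{2\pi}\int_{-\pi}^{\pi} e^{\mathrm i(j-a_in)\zeta}\,\tilde g^n\psi\,d\zeta .
$$
Since $\tilde g'=O(\zeta)$, we have $|\partial_\zeta^N(\tilde g^n\psi)|\le C_Nn^{N/2}e^{-cn\zeta^2/2}$. Integration by parts gives (4.5).

The bounds (4.6) follow from (4.5) and $a_i\ne0$. For the last one, use $\langle s-t\rangle^{-6}\lesssim\langle s\rangle^6\langle t\rangle^{-6}$ and $|k+a_in|\gtrsim|k|+n$.

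Finally, compare $K^n$ with the positive sequence $(2\pi\beta_in)^{-1/2}e^{-(j-a_in)^2/(2\beta_in)}$. By Poisson summation, their Fourier transforms differ by $O(n|\zeta|^3e^{-c''n\zeta^2}+e^{-c''n})$ for some $c''>0$. This difference has $L^2$-norm $O(n^{-3/4})$. ∎

For $z$ near $1$, let $\zeta_i(z)$ be the small root of $g_i(\zeta)=z$.

**Lemma 4.2.** *Let $\alpha$ be sufficiently small, and let $z$ be close to $1$ with $|z|>1$. Then $a_i\operatorname{Im}\zeta_i(z)>0$. For $h\in X_\alpha$, the sequence $x=(z-G)^{-1}h$ satisfies*
$$
x_j=\sum_{\pm a_i>0}c_i\,e^{\mathrm ij\zeta_i(z)}\mathbf r_i(\zeta_i(z))+O\big(e^{-\alpha|j|}\|h\|_{X_\alpha}\big),\qquad\pm j\ge0,
$$
*with $|c_i|\lesssim\|h\|_{X_\alpha}$, uniformly in $z$.*

*Proof.* The roots $\zeta_i(z)=\mathrm i(z-1)/a_i+O(|z-1|^2)$ cannot be real when $|z|>1$. The signs of their imaginary parts can therefore be read off at real $z>1$.

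By (HS1), for small $\alpha$ the only zero of $\det(I-G(\zeta))$ with $|\operatorname{Im}\zeta|\le\alpha$ is $\zeta=0$, modulo $2\pi$. For $z$ near $1$, the poles of $(z-G(\zeta))^{-1}$ in this strip are thus the $\zeta_i(z)$. Near zero this matrix equals $\sum_i\mathbf r_i\mathbf l_i/(z-g_i)$, and it is uniformly bounded on the edges of the strip.

The Fourier transform of $h$ is analytic in the strip, with $L^2$ boundary values. Shifting the inversion integral to $\operatorname{Im}\zeta=\pm\alpha$ gives the formula. ∎

*Proof of Lemma 2.1.* The symbols $\mathcal A_\pm(\zeta)=(I-G_\pm(\zeta))/(1-e^{-\mathrm i\zeta})$ are invertible for all real $\zeta$, by (HS1). Hence $\mathcal A_\pm$ is invertible on $\ell^\infty$, and on $X_\gamma$ for small $\gamma$.

The sequence $\mathcal F(\Phi_*)$ is constant. For $x=\mathbf 1_{j\ge J}(\Phi_*-u_+)$, the sequence $\mathcal F(u_++x)-f(u_+)$ therefore has finite support. It equals $\tilde{\mathcal A}x$, where $\tilde{\mathcal A}=\int_0^1\mathcal F'(u_++sx)\,ds$. For large $J$ this operator is close to $\mathcal A_+$, and so it is invertible on both spaces. Thus $x\in X_\gamma$. The left tail is treated in the same way.

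Up to a compact operator, $\mathcal A_*$ is a direct sum of two block Toeplitz operators. By the Gohberg–Krein index theorem [3], it is Fredholm with index
$$
\operatorname{wind}\det\mathcal A_+-\operatorname{wind}\det\mathcal A_- .
$$
The same holds on $X_\gamma$ for small $\gamma$, since the weight only perturbs the symbols slightly.

For $0<\zeta<2\pi$, the eigenvalues of $I-G(\zeta)$ have positive real parts. The sum of their principal arguments moves from $\frac\pi2\sum_i\operatorname{sign}a_i$ to the opposite value. The argument of $(1-e^{-\mathrm i\zeta})^d$ changes by $-\pi d$. Each winding number therefore equals the number of negative $a_i$. By (HS3), the index is $(d-\dim E_+)-\dim E_-=1$.

The kernel of $\mathcal A_*$ lies in $\mathbb R\phi_*$. Hence $\phi_*\in X_\gamma$ spans this kernel, and $\mathcal A_*$ is onto. The implicit function theorem, applied to $x\mapsto\mathcal F(\Phi_*+x)-\mathcal F(\Phi_*)$ on $X_\gamma$, yields the curve. ∎

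## 5 The linear system for constant $\theta$

Our aim here is to bound the total energy that the linear flow deposits near the shock. The important feature is that only the incoming part of the data enters through its $\ell^2$-norm.

**Proposition 5.1.** *After decreasing $\theta_*$ if necessary, we have*
$$
\sum_{n\ge0}|\mathcal M_\theta^nw|_\theta^2\lesssim\|\pi_+w_+\|^2+\|\pi_-w_-\|^2+\|Dw\|^2+|w|_\theta^2
$$
*for all $\theta\in\Theta$ and $w\in\ell^2$. Here $w_+=\mathbf 1_{j\ge[\theta]}w$ and $w_-=w-w_+$.*

By shift invariance we may assume that $[\theta]=0$, so that $|\cdot|_\theta$ is equivalent to the norm of $X_{-\alpha}$. Let $\mathbf 1_+$ and $\mathbf 1_-$ be the indicators of $j\ge0$ and $j<0$. By (3.1), the operators
$$
\mathcal L_\theta\mathbf 1_\pm-\mathbf 1_\pm G_\pm,\qquad \mathbf 1_\pm\mathcal L_\theta-G_\pm\mathbf 1_\pm \tag{5.1}
$$
are bounded from $X_{-\alpha}$ to $X_\alpha$. We first prove a limiting absorption principle.

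**Lemma 5.2.** *For $|z|>1$, the operator $z-\mathcal L_\theta$ is invertible on $\ell^2$. Uniformly in $z$ and $\theta$, we have*
$$
\|(I-P_\theta)(z-\mathcal L_\theta)^{-1}h\|_{X_{-\alpha}}\lesssim\|h\|_{X_\alpha}.
$$

*Proof.* It suffices to prove $\|(I-P_\theta)x\|_{X_{-\alpha}}\lesssim\|h\|_{X_\alpha}$ for all $x\in\ell^2$ with $(z-\mathcal L_\theta)x=h$. Indeed, this gives injectivity. The operator $z-\mathcal L_\theta$ is Fredholm for $|z|>1$ by (HS1), and its index is zero because it is invertible for large $|z|$.

The bound is clear for large $|z|$. If it fails, we find $z_k\to z$ with $|z_k|>1$, and phases $\theta_k\to\theta$ for which $\Phi(\theta)$ satisfies (HS2) and (HS3). In the local setting we may take $\theta=0$, since $\theta_*$ can be decreased. The associated sequences $y_k=(I-P_{\theta_k})x_k$ can be normalized so that
$$
(z_k-\mathcal L_{\theta_k})y_k+\kappa_k\phi(\theta_k)=h_k,\qquad\|y_k\|_{X_{-\alpha}}=1,\qquad\|h_k\|_{X_\alpha}\to0
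$$
for some $\kappa_k\in\mathbb C$.

Pairing with $\phi(\theta_k)$ shows that $\kappa_k$ is bounded. By (5.1), the sequences $(z_k-G_\pm)\mathbf 1_\pm y_k$ are bounded in $X_\alpha$. If $z\ne1$, then (HS1) bounds $y_k$ in $\ell^2$. If $z=1$, then Lemma 4.2 bounds $y_k$ in $\ell^\infty$. In both cases a subsequence converges pointwise and in $X_{-\alpha}$. The limit satisfies
$$
(z-\mathcal L_\theta)y+\kappa\phi(\theta)=0,\qquad P_\theta y=0,\qquad y\ne0 . \tag{5.2}
$$

Suppose that $z\ne1$. Then $y+\kappa(z-1)^{-1}\phi(\theta)$ lies in the $\ell^2$-kernel of $z-\mathcal L_\theta$, so it vanishes by (HS2). Applying $I-P_\theta$ gives $y=0$, a contradiction.

Suppose that $z=1$. Passing to the limit in Lemma 4.2, we see that $y_j$ converges exponentially to vectors $y_{\pm\infty}$ in the complexifications of $E_\pm$. Since $I-\mathcal L_\theta=D\mathcal F'(\Phi(\theta))$, summing (5.2) over $j$ yields
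$$
f'(u_+)y_{+\infty}-f'(u_-)y_{-\infty}+\kappa\sum_j\phi_j(\theta)=0 .
$$
By (HS3), we have $y_{\pm\infty}=0$ and $\kappa=0$. Thus $y\in\ell^2$ is a multiple of $\phi(\theta)$, which again contradicts (5.2). ∎

**Lemma 5.3.** *For every $j\in\mathbb Z$ we have*
$$
\sum_{n\ge0}|(G_\pm^nw_\pm)_j|^2\lesssim\langle j\rangle^{12}\big(\|\pi_\pm w_\pm\|^2+\|Dw_\pm\|^2\big).
$$

*Proof.* Take the plus sign and decompose $w_+$ by (4.3). The high-frequency part decays exponentially in $n$, and $\|(1-\chi)w_+\|\lesssim\|Dw_+\|$.

If $a_i<0$, then (4.6), Schur's test and (4.4) give
$$
\sum_n|(g_i^n\mathbf r_i\Pi_iw_+)_j|^2\lesssim\|\Pi_iw_+\|^2\lesssim\|\pi_+w_+\|^2+\|Dw_+\|^2 .
$$
If $a_i>0$, we use that $w_+$ vanishes on the negative integers, so that $|w_{+,k}|\lesssim\langle k\rangle^{1/2}\|Dw_+\|$. The last bound in (4.6) gives
$$
|(g_i^n\mathbf r_i\Pi_iw_+)_j|\lesssim\langle j\rangle^6\sum_{k\ge0}\langle n+k\rangle^{-3}\langle k\rangle^{1/2}\|Dw_+\|\lesssim\langle j\rangle^6\langle n\rangle^{-3/2}\|Dw_+\| .
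$$
This is square summable in $n$. ∎

*Proof of Proposition 5.1.* Put $y^n=\mathbf 1_+G_+^nw_++\mathbf 1_-G_-^nw_-$ and $h^n=\mathcal L_\theta y^n-y^{n+1}$. We have $\|Dw_\pm\|\lesssim\|Dw\|+|w|_\theta$. By Lemma 5.3 and (5.1), the sum
$$
\sum_n\big(\|y^n\|_{X_{-\alpha}}^2+\|h^n\|_{X_\alpha}^2\big)
$$
is therefore bounded by the right-hand side of the proposition.

The difference $x^n=\mathcal L_\theta^nw-y^n$ satisfies $x^0=0$ and $x^{n+1}=\mathcal L_\theta x^n+h^n$. For $|z|>1$ this gives
$$
\sum_nz^{-n}x^n=(z-\mathcal L_\theta)^{-1}\sum_nz^{-n}h^n .
$$
Apply Lemma 5.2 and Parseval's identity on $|z|=r$, and let $r\downarrow1$. We obtain
$$
\sum_n\|(I-P_\theta)x^n\|^2_{X_{-\alpha}}\lesssim\sum_n\|h^n\|^2_{X_\alpha}.
$$
The result now follows from (3.2). ∎

## 6 The far field

In this section we study the nonlinear scheme near an end state $\bar u\in\{u_-,u_+\}$, forced along a slowly moving curve. We assume that
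$$
v^{n+1}=\mathcal S(\bar u+v^n)-\bar u+h^n,\qquad|h_j^n|\le\lambda_ne^{-\alpha|j-\theta_n|},\qquad|\theta_{n+1}-\theta_n|\le\delta \tag{6.1}
$$
for $0\le n\le n_*$, and that $\|v^n\|\le\delta$ for $n\le n_*+1$. Sums over $n$ run from $0$ to $n_*$. With $j_n=[\theta_n]$, we set
$$
\Lambda^2=\sum_n\lambda_n^2,\qquad\mathsf D^2=\sum_n\|Dv^n\|^2,\qquad\mathsf S^2=\sup_{k\in\mathbb Z}\sum_n|v^n_{j_n+k}|^2,
$$
and $\mathsf E^2=\max_{n\le n_*+1}\|v^n\|^2+\mathsf D^2+\mathsf S^2$.

**Proposition 6.1.** *For sufficiently small $\delta$, the following bounds hold with constants independent of $n_*$, $\delta$ and $L$.*

1. *We have $\mathsf E\lesssim\|v^0\|+\Lambda$.*
2. *If $\bar u=u_\pm$, then for every integer $L\ge1$ we have*
$$
\frac1L\sum_n\ \sum_{0\le\pm(j-j_n)\le L}|\pi_\pm v_j^n|^2\lesssim\|v^0\|^2+(\delta+L^{-1/2})\Lambda^2 .
$$

The proof rests on a balance law for the energy densities $e_i=y_i^2$ of the real amplitudes $y_i=\Pi_iv$. We write
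$$
\mathcal S(\bar u+v)-\bar u=Gv-D\mathcal Q(v),\qquad \mathcal Q(v)=\mathcal F(\bar u+v)-f(\bar u)-\mathcal F'(\bar u)v .
$$
We also introduce the symbols
$$
b_i=(1-e^{-\mathrm i\zeta})\left(\frac{1-|g_i|^2}{|1-e^{-\mathrm i\zeta}|^2}\right)^{1/2}.
$$
The quotient is smooth, even and positive. Hence $b_i$ has real coefficients, and $\|b_ix\|$ is comparable to $\|Dx\|$. Quantities without a time index are evaluated at time $n$.

**Lemma 6.2.** *We have*
$$
e_i^{n+1}-e_i+D(a_ie_i+\rho_i)=-(b_iy_i)^2+s_i, \tag{6.2}
$$
*where $|\rho_i|\lesssim v^\sharp(Dv)^\sharp+\delta e_i$ and*
$$
|s_i|\lesssim(Dv)^\sharp\Big[\delta(Dv)^\sharp+(v^\sharp)^3+\sum_{k\ne i}|y_iy_k|\Big]+\lambda_n\langle j-\theta_n\rangle^{-4}(v^\sharp+\lambda_n). \tag{6.3}
$$

*Proof.* We have $y_i^{n+1}=g_iy_i-D\Pi_i\mathcal Q(v)+\Pi_ih$ and $|D\Pi_i\mathcal Q(v)|\lesssim\delta(Dv)^\sharp$. After squaring, the terms that contain $h$ are bounded by the last term of (6.3). Write $\equiv$ for equality up to $O\big(\delta((Dv)^\sharp)^2\big)$. By (4.2), the remaining terms satisfy
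$$
\big(g_iy_i-D\Pi_i\mathcal Q\big)^2\equiv(g_iy_i)^2-2y_iD\Pi_i\mathcal Q .
$$

Consider the first term. Let $g_{i,p}$ and $b_{i,p}$ be the coefficients of $T^p$, and put $c_{pq}=g_{i,p}g_{i,q}+b_{i,p}b_{i,q}$. Since $|g_i|^2+|b_i|^2=1$, we have $\sum c_{pq}T^{p-q}=I$. Using (2.1), we get
$$
(g_iy_i)^2+(b_iy_i)^2=\sum_{p,q}c_{pq}T^q\big(y_iT^{p-q}y_i\big)=e_i+D\sum_{p,q}c_{pq}S_q\big(y_iT^{p-q}y_i\big).
$$
The last sum equals $-a_ie_i+O(v^\sharp(Dv)^\sharp)$, because $\sum qc_{pq}=-a_i$.

For the second term, split $\mathcal Q=\mathcal Q_2+\mathcal Q_3$ into its quadratic Taylor part and a remainder. Then $|D\mathcal Q_3|\lesssim(v^\sharp)^2(Dv)^\sharp$, so the contribution of $\mathcal Q_3$ belongs to $s_i$. By (4.2) and (4.4), there are constants $q^i_{kl}$ with
$$
\Pi_i\mathcal Q_2(v)=\sum_{k,l}q^i_{kl}y_ky_l+R,\qquad|R|\lesssim v^\sharp(Dv)^\sharp .
$$
The discrete Leibniz rule gives $y_iDR\equiv D(y_iR)$. For $k,l\ne i$ it also gives
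$$
\begin{aligned}
y_iD(y_i^2)&\equiv\tfrac23D(y_i^3),\\
y_iD(y_iy_k)&\equiv D(y_i^2y_k)-y_iy_kDy_i,\\
y_iD(y_ky_l)&\equiv y_iy_kDy_l+y_iy_lDy_k .
\end{aligned}
$$
The exact differences contribute to $\rho_i$. Every other term contains a product $y_iy_k$ with $k\neq i$, and contributes to $s_i$. ∎

Put $\sigma_n=\|Dv^n\|^2+\sum_i\|s_i^n\|_1$, and define the cumulative energies $I_{i,j}=\sum_{j'\le j}e_{i,j'}$. Summing (6.2) gives
$$
I_i^{n+1}-I_i=-a_ie_i+O\big(\delta e_i+v^\sharp(Dv)^\sharp+\sigma_n\big). \tag{6.4}
$$
We now use that waves of different families cross each other.

**Lemma 6.3.** *For $i\ne k$ we have $\sum_n\|y_i^ny_k^n\|^2\lesssim\delta^2\big(\|v^0\|^2+\sum_n\sigma_n\big)$.*

*Proof.* We may assume that $a_i>a_k$. Put $\bar I_{k,j}=\sum_{j'\ge j}e_{k,j'}$ and
$$
\mathcal I^n=\sum_{j\le j'}e^n_{i,j}e^n_{k,j'}\ge0 .
$$
Then
$$
\mathcal I^{n+1}-\mathcal I^n=\sum_j(I_i^{n+1}-I_i)\,e_k^{n+1}+\sum_je_i\,(\bar I_k^{n+1}-\bar I_k).
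$$
By (6.2) and $|De_k|\lesssim v^\sharp(Dv)^\sharp$, both $\bar I_k^{n+1}-\bar I_k-a_ke_k$ and $e_k^{n+1}-e_k$ are $O(\delta e_k+v^\sharp(Dv)^\sharp+\sigma_n)$.

We first insert (6.4). Its $O(\sigma_n)$ term contributes $O(\delta^2\sigma_n)$, because $\|e_k^{n+1}\|_1\lesssim\delta^2$. In the remaining terms we insert the two bounds above and use (4.1). This yields
$$
\mathcal I^{n+1}-\mathcal I^n\le-(a_i-a_k-C\delta)\sum_je_ie_k+C\delta^2\sigma_n .
$$
Sum over $n$ and use $\mathcal I^0\lesssim\delta^2\|v^0\|^2$. ∎

*Proof of Proposition 6.1.* Write $\mathsf R=\sum_{i,n}\|s_i^n\|_1$. From (6.3), (4.1) and Lemma 6.3 we obtain
$$
\mathsf R\lesssim\delta\mathsf D\big(\|v^0\|+\mathsf D+\mathsf R^{1/2}\big)+\Lambda(\mathsf S+\Lambda),
$$
and therefore
$$
\mathsf R\lesssim\delta\mathsf E^2+\Lambda(\mathsf E+\Lambda). \tag{6.5}
$$
The terms of (6.3) that do not contain $\lambda_n$ contribute only $O(\delta(\mathsf E^2+\Lambda^2))$.

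Summing (6.2) over space and time bounds $\|y_i^n\|^2$ and $\sum_n\|Dy_i^n\|^2$ by a multiple of $\|v^0\|^2+\mathsf R$. By (4.3) and Duhamel's formula,
$$
\sum_{n\le n_*+1}\|(1-\chi)v^n\|^2\lesssim\|v^0\|^2+\delta^2\mathsf D^2+\Lambda^2 .
$$
Together these give
$$
\max_n\|v^n\|^2+\mathsf D^2\lesssim\|v^0\|^2+\Lambda^2+\mathsf R . \tag{6.6}
$$

For integers $k$ and $L\ge0$, introduce the moving weight
$$
\omega_j^n=\min\Big\{1,\max\Big\{0,\frac{j-\theta_n-k+1}{L+3}\Big\}\Big\},\qquad \eta_j^n=\omega_{j+1}^{n+1}-\omega_j^{n+1}.
$$
We have $0\le\eta_j^n\le(L+3)^{-1}$, with equality on the right for $k\le j-j_n\le k+L$. Moreover, $|\omega^{n+1}-\omega^n|\le\delta(L+3)^{-1}$. Both $\eta^n$ and $\omega^{n+1}-\omega^n$ vanish outside a bounded neighbourhood of this window.

Multiply (6.2) by $\omega^{n+1}$ and sum by parts in $j$ and $n$. The result is
$$
\begin{aligned}
-a_i\sum_{n,j}\eta^ne_i^n={}&\sum_j\big(\omega^0e_i^0-\omega^{n_*+1}e_i^{n_*+1}\big)+\sum_{n,j}\omega^{n+1}\big(s_i-(b_iy_i)^2\big)\\
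&+O\big((L+1)^{-1/2}\mathsf S\mathsf D+\delta\mathsf S^2\big).
\end{aligned} \tag{6.7}
$$
The error term collects $\sum\eta^n\rho_i$ and $\sum(\omega^{n+1}-\omega^n)e_i$.

Taking $L=0$ and using (4.4), we find
$$
\mathsf S^2\lesssim\max_n\|v^n\|^2+\mathsf D^2+\mathsf R+\mathsf S\mathsf D+\delta\mathsf S^2 .
$$
With (6.6) this gives $\mathsf E^2\lesssim\|v^0\|^2+\Lambda^2+\mathsf R$. Item 1 now follows from (6.5). We also obtain
$$
\sum_n\sigma_n\lesssim\|v^0\|^2+\Lambda^2 . \tag{6.8}
$$

For item 2 with the plus sign, take $a_i<0$ and $k=0$ in (6.7), and discard the nonpositive terms on the right. Since $\omega_j^{n+1}\lesssim\langle j-\theta_n\rangle/L$, the last term of (6.3) contributes $O(L^{-1}\Lambda(\mathsf S+\Lambda))$. Hence
$$
\frac1L\sum_n\sum_{0\le j-j_n\le L}e^n_{i,j}\lesssim\|v^0\|^2+(\delta+L^{-1/2})(\mathsf E^2+\Lambda^2).
$$
Replacing $y_i$ by $\mathbf l_i(0)v$ costs $O(L^{-1}\mathsf D^2)$, so the claim follows from item 1. For the minus sign, take $a_i>0$ and use the weight $1-\omega$ with $k=-L$. ∎

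## 7 Slowly varying phase

We now prove Proposition 3.3, and work under its hypotheses. Write $\Lambda^2=\sum_{n\le n_*}|w^n|^2_{\theta_n}$. By Lemmas 3.1 and 3.2, both $w_\pm$ satisfy (6.1), with $\lambda_n=C|w^n|_{\theta_n}$ and with $C\delta$ in place of $\delta$. Proposition 6.1 gives
$$
\max_{n\le n_*+1}\|w^n\|^2+\sum_n\|Dw^n\|^2+\sup_k\sum_n|w^n_{j_n+k}|^2\lesssim\|w^0\|^2+\Lambda^2 . \tag{7.1}
$$
It remains to show that $\Lambda\lesssim\|w^0\|$. To this end we freeze the phase, in the spirit of [10, §6].

**Lemma 7.1.** *For every $N\ge1$ there is a constant $C_N$ with the following property. If $C_N\delta\le1$, $0\le k\le N$ and $n+k\le n_*$, then $|\theta_{n+k}-\theta_n|\le1$ and*
$$
|w^{n+k}-\mathcal M_{\theta_n}^kw^n|_{\theta_n}\le C_N\delta\,|w^n|_{\theta_n}.
$$

*Proof.* Lemma 3.1 gives $|\theta_{n+k}-\theta_n|\lesssim N\delta$. For $|\theta-\theta_n|\le1$ the norms $|\cdot|_\theta$ are uniformly equivalent. In these norms $\mathcal M_\theta$ is bounded and Lipschitz in $\theta$, by (3.1). Lemma 3.1 therefore implies
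$$
|w^{n+k+1}-\mathcal M_{\theta_n}w^{n+k}|_{\theta_n}\lesssim N\delta\,|w^{n+k}|_{\theta_n}.
$$
The claim follows by induction on $k$. ∎

*Proof of Proposition 3.3.* Let $C_0\ge1$ bound $\mathcal M_\theta$ in the norm $|\cdot|_\theta$. Fix an integer $C_1$ such that $L=C_1N$ satisfies $NC_0^{2N}e^{-\alpha L}\le1$ for all $N\ge1$. The truncation $\tilde w^n=\mathbf 1_{|j-j_n|\le L}w^n$ then obeys
$$
\sum_{k<N}|\mathcal M_{\theta_n}^k(w^n-\tilde w^n)|^2_{\theta_n}\lesssim\|e^{-\alpha|j-\theta_n|/2}w^n\|^2 .
$$

Assume that $NC_N^2\delta^2\le1$. We apply Lemma 7.1 to $w^n$ and Proposition 5.1 to $\tilde w^n$. With a constant independent of $N$, this gives
$$
\begin{aligned}
\sum_{\substack{0\le k<N\\ n+k\le n_*}}|w^{n+k}|^2_{\theta_{n+k}}\lesssim{}&\sum_\pm\sum_{|j-j_n|\le L}|\pi_\pm w^n_{\pm,j}|^2\\
&+\|Dw^n\|^2+\sum_\pm|w^n_{j_n\pm L}|^2+\|e^{-\alpha|j-\theta_n|/2}w^n\|^2 .
\end{aligned}
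$$

Now sum over $0\le n\le n_*$. On the left, every time index from $N-1$ to $n_*$ is counted $N$ times. By Lemma 3.1, the earlier terms are bounded by an $N$-dependent multiple of $\|w^0\|^2$. On the right, we use item 2 of Proposition 6.1 for the first line and (7.1) for the second. After division by $N$ we obtain
$$
\Lambda^2\le C_N'\|w^0\|^2+C\big(\delta+N^{-1/2}\big)\Lambda^2,
$$
where $C$ is independent of $N$ and $\delta$.

Choose $N$ large and then $\delta$ small. This gives $\Lambda\lesssim\|w^0\|$, and (7.1) completes the proof. ∎

## 8 The asymptotic phase

Our final goal is Theorem 2.2. We show that conservation of mass confines the phase and determines its limit. In this section $j_n=0$, since $\theta_*<\frac12$.

Put $Y(\theta)=\sum_j(\Phi(\theta)-\Phi_*)_j$, so that $Y'(0)=\sum_j\phi_{*,j}$. By (HS3) and the inverse function theorem, for small $\theta_*$ and $\varepsilon$ there are unique $\theta_\infty\in[-\theta_*,\theta_*]$ and $\bar\mu_\pm\in E_\pm$ with
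$$
\sum_j(u^0-\Phi_*)_j=Y(\theta_\infty)+\bar\mu_++\bar\mu_- .
$$
All three are $O(\varepsilon)$. This proves item 2 of the theorem.

Write $\mu_\pm^n=\bar\mu_\pm-\sum_jw^n_{\pm,j}$. Conservation of mass gives $Y(\theta_n)-Y(\theta_\infty)=\mu_+^n+\mu_-^n$. Using (HS3) again, we find
$$
|\theta_n-\theta_\infty|+|\mu_+^n|+|\mu_-^n|\lesssim|\pi_+\mu_+^n|+|\pi_-\mu_-^n| . \tag{8.1}
$$

We give the estimates for $v=w_+$. The left half is treated identically after reflecting the lattice. Define the primitive $V=V_+$ by
$$
V_j^n=\bar\mu_+-\sum_{j'>j}v^n_{j'}\quad(j\ge0),\qquad V^n_j=0\quad(j<0).
$$
Then $DV^n=v^n+\mu_+^n\mathbf 1_{j=0}$. Summing the equation in Lemma 3.2 gives
$$
V^{n+1}=GV^n-\mathcal Q(v^n)+O\big((|\mu_+^n|+\|w^n\|)e^{-\alpha|j|}\big). \tag{8.2}
$$

Fix a small constant $\delta_1$, and suppose that
$$
\|V_\pm^n\|_\infty+|\theta_n|+\|w^n\|\le\delta_1,\qquad0\le n\le n_* . \tag{8.3}
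$$
Proposition 3.3 and (6.8) show that
$$
\tau_k:=\max_{k\le n\le n_*+1}\|v^n\|^2+\sum_{n=k}^{n_*}\sigma_n\lesssim\varepsilon^2 .
$$
They also show that the results of §6 apply with $\delta=O(\varepsilon)$. We set
$$
M_0=\varepsilon+\max_{n\le n_*+1}\big(|\mu_+^n|+|\mu_-^n|\big),\qquad M=M_0+\max_{n\le n_*+1}\big(\|V_+^n\|_\infty+\|V_-^n\|_\infty\big).
$$
By (8.2) and (8.3), we have $M\lesssim\delta_1+\varepsilon$.

The partial sums of $v$ are $O(M)$. A summation by parts in each component therefore gives $\|v\|_4^4\lesssim M\|v\|_4^2\|Dv\|$, and hence
$$
\|v^n\|_4^4\lesssim M^2\|Dv^n\|^2 . \tag{8.4}
$$

Let $W_i=\Pi_iV$, and let $K^n$ be the kernel of $g_i^n$. Put $\Gamma_i=\sum_{n\ge0}|K^n|*\langle\cdot\rangle^{-4}$. By (4.6), this sequence is bounded. If $a_i<0$, then also $\Gamma_{i,j}\lesssim\langle j\rangle^{-1}$ for $j\ge0$.

**Lemma 8.1.** *Assume (8.3) with $\delta_1$ and $\varepsilon$ sufficiently small. For $0\le k\le n\le n_*+1$ we have the pointwise bound*
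$$
|W_i^n|\lesssim\big|g_i^{n-k}W_i^k\big|+\big|g_i^{n-k}\big((W_i^k)^2\big)\big|+\tau_k+M\tau_k^{1/2}+(M_0+M^2)\Gamma_i .
$$

*Proof.* Write $e=\sum_le_l$. By (4.1) and (4.4), we have $(v^\sharp)^2\lesssim e+\sigma_n$ and $(Dv)^\sharp\lesssim\sigma_n^{1/2}$. Thus (8.2) gives
$$
W_i^{n+1}=g_iW_i+O\big(e+\sigma_n+M_0\langle j\rangle^{-4}\big). \tag{8.5}
$$
We must control the accumulated effect of the term $e$. For this we construct a bounded sequence that has $e$ as a sink.

Since $\sum_pg_{i,p}=1$, we have
$$
(g_iW_i)^2=g_i(W_i^2)-\tfrac12\sum_{p,q}g_{i,p}g_{i,q}(T^pW_i-T^qW_i)^2 .
$$
Here $T^pW_i-T^qW_i=(p-q)y_i+O(\sigma_n^{1/2}+M\langle j\rangle^{-4})$, with constants that grow polynomially in $p$ and $q$. Expanding $|g_i|^2$ at zero shows that $\frac12\sum g_{i,p}g_{i,q}(p-q)^2=\beta_i$. Squaring (8.5) therefore yields
$$
(W_i^{n+1})^2=g_i(W_i^2)-\beta_ie_i+O(\mathcal E),
$$
where
$$
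\mathcal E=Me+(e\sigma_n)^{1/2}+\sigma_n+M^2\langle j\rangle^{-4}.
$$

The symbol $g_i-I+a_iD$ vanishes to second order at zero. Hence $g_iI_l=I_l-a_ie_l+O(v^\sharp(Dv)^\sharp)$, and (6.4) becomes
$$
I_l^{n+1}=g_iI_l-(a_l-a_i)e_l+O(\mathcal E).
$$
Consequently, the sequence
$$
Z=\frac{W_i^2}{\beta_i}+\sum_{l\ne i}\frac{I_l}{a_l-a_i}
$$
satisfies $Z^{n+1}=g_iZ-e+O(\mathcal E)$. For small $M$, Young's inequality allows us to rewrite this as
$$
Z^{n+1}=g_iZ^n-z^n+O\big(\sigma_n+M^2\langle j\rangle^{-4}\big),\qquad\tfrac12e^n\le z^n\le\tfrac32e^n .
$$

We have $0\le I_l^n\lesssim\|v^n\|^2$, and so $Z^n\ge-C\|v^n\|^2$. Duhamel's formula and (4.6) now give
$$
\sum_{t=k}^{n-1}K^{n-1-t}*z^t\le C\Big(\big|g_i^{n-k}\big((W_i^k)^2\big)\big|+\tau_k+M^2\Gamma_i\Big).
$$
By Lemma 4.1 and (8.4), replacing $K^{n-1-t}$ by $|K^{n-1-t}|$ changes the left side by at most
$$
C\sum_{t=k}^{n-1}\langle n-t\rangle^{-3/4}\|v^t\|_4^2\lesssim M\tau_k^{1/2}.
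$$
This bounds $\sum_t|K^{n-1-t}|*e^t$. The claim follows from Duhamel's formula for (8.5). ∎

*Proof of Theorem 2.2.* We first close the bootstrap (8.3). We have $\|V^0\|_\infty\lesssim\varepsilon$, so Lemma 8.1 with $k=0$ gives
$$
|W_i^n|\lesssim\varepsilon+M^2+M_0\Gamma_i .
$$
By (4.4) and the analogous estimate on the left, this implies $M\lesssim M_0+M^2$.

For $a_i<0$ and $L\ge1$, the definition of $V$ and (4.4) give
$$
|\mathbf l_i(0)\mu_+^n|\lesssim|W^n_{i,L}|+L^{1/2}\|v^n\|+M_0L^{-1}. \tag{8.6}
$$
Combining this with (8.1), we obtain $M_0\lesssim L^{1/2}\varepsilon+M^2+M_0L^{-1}$. A fixed large choice of $L$ yields $M\lesssim\varepsilon+M^2$.

For small $\delta_1$ we conclude that $M\lesssim\varepsilon$. By (8.1), also $|\theta_n|\lesssim\varepsilon$ for $n\le n_*+1$. If $\varepsilon_0$ is small, (8.3) therefore holds for all $n$ by induction. This proves item 1, and we may now take $n_*=\infty$.

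Next we show that $\|v^n\|\to0$. For $k<n$ we have
$$
v^n=G^{n-k}v^k+\sum_{t=k}^{n-1}G^{n-1-t}\big(h_+^t-D\mathcal Q(v^t)\big).
$$
By (4.3), we have $|G(\zeta)^n|\lesssim e^{-c''n\zeta^2}$ for some $c''>0$. The first term thus tends to zero in $\ell^2$ as $n\to\infty$.

Since $\sum_n\zeta^2|G(\zeta)^n|^2\lesssim1$, the squared norm of the contribution of $\mathcal Q$ is $O(\sum_{t\ge k}\|v^t\|_4^4)$. By (4.3), (4.6) and Schur's test, the squared norm of the contribution of $h_+$ is $O(\sum_{t\ge k}|w^t|_{\theta_t}^2)$. Both sums tend to zero as $k\to\infty$, by (8.4) and Proposition 3.3. Hence $\|w^n\|\to0$, and so $\tau_k\to0$.

Finally, let $a_i<0$. For fixed $k$, the bounded sequence $W_i^k$ tends to $\mathbf l_i(0)\bar\mu_+=0$ as $j\to+\infty$. By (4.5), the first two terms in Lemma 8.1 therefore tend to zero at each fixed site as $n\to\infty$. Letting $k\to\infty$ afterwards, we obtain
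$$
\limsup_{n\to\infty}|W^n_{i,L}|\lesssim\varepsilon L^{-1}.
$$
As $L$ is arbitrary, (8.6) shows that $\pi_+\mu_+^n\to0$. In the same way $\pi_-\mu_-^n\to0$. Now (8.1) gives $\theta_n\to\theta_\infty$, which together with $\|w^n\|\to0$ proves item 3. ∎
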